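\documentclass[10pt,a4paper]{amsart}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\Capa}{Cap}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\MM}{\mathbf{M}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Doubly singular equations in the sub-critical range]{Doubly singular equations in the sub-critical range: initial traces, extinction and Harnack estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

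\begin{abstract}
We consider nonnegative solutions to the Cauchy problem for doubly nonlinear fast diffusion equations, including the singular $p$-Laplace equation, in the critical and sub-critical range. We show that a single capacity governs this range. A measure is an initial trace if and only if it vanishes on sets of zero capacity. In the sub-critical case a solution becomes extinct if and only if its trace is bounded by a multiple of the capacity. The extinction time, and the time at which a solution becomes bounded near a given point, are determined up to structural constants. We also prove a Harnack inequality with a capacitary waiting time and a constant that does not depend on the solution.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the behavior of nonnegative solutions to equations modeled on
\begin{align}\label{model}
\partial_t u-\nabla\cdot(u^{m-1}|\nabla u|^{p-2}\nabla u)=0\quad\text{in }\R^n\times(0,\infty),
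\end{align}
when the parameters satisfy
\begin{align}\label{range}
p>1,\qquad 2<m+p\le 3-\frac pn .
\end{align}
For $m=1$ this is the $p$-Laplace equation with $p\le\frac{2n}{n+1}$, and for $p=2$ it is the fast diffusion equation with $m\le\frac{n-2}{n}$. The case of equality in \eqref{range} is called critical, and the rest of the range sub-critical.

The supercritical range $3-\frac pn<m+p<3$ is well understood. For $p<2$ and $m>1$, Vespri and Vestberg \cite{VV} gave a self-contained theory which leads from an $L^1$-Harnack inequality to sup-bounds, H\"older continuity and a pointwise Harnack inequality. The Harnack inequality was extended to all supercritical exponents in \cite{BDGLS}. The exact range in which bounded solutions are H\"older continuous is now known as well, see \cite{LS} and \cite{CHSL}. In the range \eqref{range}, on the other hand, there is no fundamental solution \cite{BF}, integrable data can produce unbounded solutions, and the usual Harnack inequality is false \cite{DGV1,BDGLS}. Four basic questions arise.

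\emph{Which measures are initial data?} All locally integrable functions are admissible \cite{HP,DH}. For $p=2$, Pierre \cite{Pi} characterized the admissible measures by a capacity. His argument uses the linearity of the Laplacian, and we know of no counterpart for $p\neq 2$.

\emph{Which solutions become extinct, and when?} Put $r_*=n(3-m-p)/p$. In the sub-critical case it is sufficient that the datum belongs to $L^{r_*}$, or to the Marcinkiewicz space $L^{r_*,\infty}$, and it is necessary that it belongs to the Morrey space with the same scaling. We refer to \cite{BC2} and to the book of V\'azquez \cite{Va}. To our knowledge the gap between these conditions has not been closed even for $p=2$.

\emph{When does a solution become bounded?} This happens at once for data in $L^r_{\rm loc}$ with $r>r_*$, see \cite{DH,BV,BIV}. For data in $L^{r_*,\infty}$ it can happen with a delay \cite{Va}.

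\emph{What replaces the Harnack inequality?} Substitutes were found in \cite{BV,BIV,DGV2,FSV}. Their constants depend on the solution, through a quotient of its $L^r$ and $L^1$ averages.

We answer these questions in terms of the Bessel and Riesz capacities of order $p$ and exponent
\begin{align*}
s:=\frac1{3-m-p}.
\end{align*}
A measure $\mu$ is an initial trace exactly when it does not charge sets of zero capacity (Theorem \ref{theo:trace}). The quantity
\begin{align*}
\Theta(\mu)=\sup_{K\text{ compact}}\Big(\frac{\mu(K)}{\Capa(K)}\Big)^{3-m-p}
\end{align*}
is comparable to the extinction time (Theorem \ref{theo:ext}). Its local version is comparable to the time needed for the solution to become bounded (Theorem \ref{theo:bdd}). It is also the waiting time in a Harnack inequality whose constant depends only on the equation (Theorem \ref{theo:harnack}).

The proofs rest on two estimates. The first extends the $L^1$-Harnack inequality from balls to arbitrary compact sets (Theorem \ref{theo:L1}). The second bounds $u(x,t)$ by an elliptic potential of the initial trace (Theorem \ref{theo:pot}). For $p=2$ such a bound is classical, and follows by applying the Newtonian potential to the equation. We replace this step by an estimate showing that the flow cannot concentrate mass. We then combine it with the monotonicity inequality of B\'enilan and Crandall \cite{BC1} and the potential estimate of Kilpel\"ainen and Mal\'y \cite{KM}. The same capacity appears in the elliptic theory of Lane--Emden equations, with a source in \cite{PV} and with absorption in \cite{BP,BNV}, and we borrow the potential theoretic tools used there.

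The coefficients may be measurable in $x$, and no growth condition at infinity is imposed. Unlike in \cite{VV}, however, the vector field must be monotone, homogeneous and independent of time, and the solutions are defined on the whole space. We do not address uniqueness for measure data. Our estimates hold for every solution with the given trace.

\section{Setting and main results}
Throughout the paper we assume \eqref{range} and write
\begin{align*}
\beta:=1+\frac{m-1}{p-1}>0,\qquad \kappa:=\beta(p-1)=m+p-2\in(0,1).
\end{align*}
Thus $s=\frac1{1-\kappa}$, and its conjugate exponent is $s'=\frac1\kappa$. The last inequality in \eqref{range} says that $ps\le n$. In particular $p<n$. As in \cite{VV}, we let the gradient act on $u^\beta$ and study
\begin{align}\label{eq}
\partial_t u-\nabla\cdot A(x,\nabla u^\beta)=0 .
\end{align}
Here $A$ is a Carath\'eodory vector field such that, for $\xi\ne\xi'$ and $a>0$,
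\begin{gather}
\label{struct1} A(x,\xi)\cdot\xi\ge C_0|\xi|^p,\qquad |A(x,\xi)|\le C_1|\xi|^{p-1},\\
\label{struct2} (A(x,\xi)-A(x,\xi'))\cdot(\xi-\xi')>0,\qquad A(x,a\xi)=a^{p-1}A(x,\xi).
\end{gather}
Equation \eqref{model} corresponds to $A(x,\xi)=\beta^{1-p}|\xi|^{p-2}\xi$.

We recall the standard existence theory, which is based on implicit time discretization and on the T-accretivity of the operator in $L^1$; see for instance \cite{AL,BW}. It provides a continuous semigroup $S_t$ on the nonnegative functions in $L^1(\R^n)$, with $S_t0=0$ and
\begin{align}\label{contr}
\int_{\R^n}(S_tf-S_tg)_+\d x\le\int_{\R^n}(f-g)_+\d x .
\end{align}
If $f$ is also bounded, then $u(t)=S_tf$ satisfies $0\le u\le\|f\|_\infty$ and $\nabla u^\beta\in L^p(\R^n\times(0,\infty))$, and it solves \eqref{eq} in the sense of distributions. We call such a function a \emph{regular solution}.

By homogeneity, $S_t(af)=aS_{a^{\kappa-1}t}f$. Since $S_tf\le S_t(af)$ for $a\ge1$, we obtain the B\'enilan--Crandall inequality \cite{BC1}
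\begin{align}\label{BC}
u(t_2)\le (t_2/t_1)^s\,u(t_1)\quad\text{a.e. in }\R^n,\qquad 0<t_1<t_2 .
\end{align}

In the range \eqref{range}, solutions with rough data need not have finite energy at positive times. We therefore define them by approximation.

\begin{defin}\label{def:sol}
A map $u\colon(0,\infty)\to L^1_{\rm loc}(\R^n)$ is a \emph{solution} to \eqref{eq} if there are regular solutions $u_j$ such that $u_j(t)\to u(t)$ in $L^1_{\rm loc}(\R^n)$ for every $t>0$. A Radon measure $\mu\ge0$ is the \emph{initial trace} of $u$ if $\int u(t)\varphi\d x\to\int\varphi\d\mu$ as $t\to0$, for all $\varphi\in C_c(\R^n)$.
\end{defin}

This class contains the semigroup solutions. It also contains their increasing limits, which is how data in $L^1_{\rm loc}$ are usually treated. Nothing is assumed about the convergence of $u_j(0)$. Every solution satisfies \eqref{BC}, and every solution has an initial trace (Lemma \ref{lem:trace}). See also Remark \ref{rem:distr}.

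For $0<\rho\le\infty$ we define the truncated Riesz potential and its capacity by
\begin{gather*}
\II_\rho\mu(x):=\int_{|x-y|<\rho}\frac{\d\mu(y)}{|x-y|^{n-p}},\\
\Capa_\rho(E):=\inf\big\{\|\phi\|_{L^s(\R^n)}^s:\ \phi\ge0,\ \II_\rho\phi\ge1\text{ on }E\big\}.
\end{gather*}
Then $\Capa_1$ is comparable to the Bessel capacity $C_{p,s}$, and $\Capa:=\Capa_\infty$ is the Riesz capacity. We set
\begin{align*}
\Theta(\mu;B_\rho(x_o)):=\sup_{K\subset B_\rho(x_o)}\Big(\frac{\mu(K)}{\Capa_\rho(K)}\Big)^{\frac1s},\qquad
\Theta(\mu):=\sup_{K\subset\R^n}\Big(\frac{\mu(K)}{\Capa(K)}\Big)^{\frac1s},
\end{align*}
where $K$ is compact and $0/0=0$. These quantities have the dimension of time.

In the following statements, $c\ge1$ depends only on $m,n,p,C_0,C_1$.

\begin{theo}[Initial traces]\label{theo:trace}
A Radon measure $\mu\ge0$ on $\R^n$ is the initial trace of a solution to \eqref{eq} if and only if $\mu(K)=0$ for every compact set $K$ with $\Capa_1(K)=0$.
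\end{theo}

\begin{theo}[Local boundedness]\label{theo:bdd}
Let $u$ be a solution with initial trace $\mu$, and let $x_o\in\R^n$ and $\rho,t>0$.
\begin{enumerate}
\item[(i)] If $t\ge c\,\Theta(\mu;B_{2\rho}(x_o))$, then $u(t)\le c\,(t/\rho^p)^s$ a.e. in $B_\rho(x_o)$.
\item[(ii)] Conversely, $\Theta(\mu;B_\rho(x_o))\le c\,t+c\,\rho^p\esssup_{B_{2\rho}(x_o)}u(t)^{1/s}$.
\end{enumerate}
In particular, let $\Theta_o:=\lim_{\rho\to0}\Theta(\mu;B_\rho(x_o))$. Then $u(t)$ is bounded near $x_o$ if $t>c\,\Theta_o$, and it is unbounded in every neighborhood of $x_o$ if $t<\Theta_o/c$.
\end{theo}

\begin{theo}[Extinction]\label{theo:ext}
Suppose that $m+p<3-\frac pn$. Let $u$ be a solution with initial trace $\mu$, and let $T:=\inf\{t>0:u(t)\equiv0\}\in[0,\infty]$. Then
\begin{align}\label{exttime}
c^{-1}\Theta(\mu)\le T\le c\,\Theta(\mu).
\end{align}
Moreover, if $u(t)=S_tf$ with $f\in L^1(\R^n)$, then for all $t>0$
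\begin{align}\label{massformula}
c^{-1}\mathcal K(ct)\le\int_{\R^n}u(t)\d x\le2\,\mathcal K(t/c),\qquad
\mathcal K(t):=\sup_{K\text{ compact}}\Big[\int_Kf\d x-t^s\Capa(K)\Big].
\end{align}
\end{theo}

\begin{theo}[Harnack inequality]\label{theo:harnack}
Let $u$ be a solution with initial trace $\mu$. If $t>0$ and $t\ge c\,\Theta(\mu;B_{16\rho}(x_o))$, then
\begin{align}\label{harnack}
\esssup_{B_\rho(x_o)}u(2t)\le c\,\essinf_{B_\rho(x_o)}u(t).
\end{align}
\end{theo}

\begin{rem}
Let $ps<n$. Since $\Capa(K)\ge c^{-1}|K|^{1-ps/n}$ and $\Capa(B_r)=c\,r^{n-ps}$, the estimate \eqref{exttime} contains both the Marcinkiewicz and the Morrey condition. Neither of them is exact. The surface measure of a sphere has finite $\Theta$. On the other hand, let $\sigma$ be the Hausdorff measure on a compact Ahlfors regular set $F$ of dimension $n-ps$. Such a set has zero capacity \cite[Chapter 5]{AH}. The mollifications of $\sigma$ at scale $\varepsilon$ have fixed mass and bounded Morrey norms. Their extinction times nevertheless tend to infinity, because $\Capa(F+\bar B_\varepsilon)\to0$.
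\end{rem}

\begin{rem}
In \eqref{harnack} the supremum is taken at the later time. In the sub-critical case the opposite order is ruled out by extinction. A waiting time is needed, since by Theorem \ref{theo:bdd} the left-hand side is infinite as long as $2t<\Theta_o/c$.
\end{rem}

\section{Preliminaries}
\subsection{Notation}
The \emph{data} are $m,n,p,C_0,C_1$. The letter $c$ denotes constants that depend only on the data. We write $B_r=B_r(0)$ and denote the Hardy--Littlewood maximal operator by $\mathcal M$. A function $f\ge0$ is identified with the measure $f\d x$. We fix exponents
\begin{align*}
\theta:=\min\Big\{1,\frac1{p-1}\Big\},\qquad \kappa<\gamma<\frac{n\kappa}{n-p},
\end{align*}
where $\gamma$ depends only on the data. Note that $\gamma<1$ by \eqref{range}.

If $u$ is a solution and $k,\rho>0$, then $k^{-1}u(x_o+\rho x,k^{1-\kappa}\rho^pt)$ solves an equation with the same data. Since $\Capa_{\rho R}(\rho E)=\rho^{n-ps}\Capa_R(E)$, all our statements are invariant under this rescaling.

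\subsection{Potentials and capacities}
For $0<R<\infty$ and $r_i=2^{-i}R$ we set
\begin{align*}
\PP_R\mu(x):=\bigg[\sum_{i=0}^\infty\Big(\frac{\mu(B_{r_i}(x))}{r_i^{n-p}}\Big)^\theta\bigg]^{\frac1\theta},\qquad
\MM_R\mu(x):=\sup_{i\ge0}\frac{\mu(B_{r_i}(x))}{r_i^{n-p}} .
\end{align*}
If $p\le2$, then $\PP_R\mu$ is comparable to $\II_R\mu$. If $p>2$, it is the power $p-1$ of a discrete Wolff potential. The map $\mu\mapsto(\PP_R\mu)^\theta$ is subadditive, and $\PP_R\mu\le c\,\PP_{R'}\mu$ when $R\le R'$.

The capacities $\Capa_\rho$ are subadditive and outer regular, and they decrease as $\rho$ grows. We shall also use the following known facts.

\begin{lem}\label{lem:cap}
\begin{enumerate}
\item[(i)] $\Capa_1(B_r(x))\le c\,r^{n-ps}$ for $r\le2$. If $ps<n$ and $E\subset B_\rho$, then $\Capa_\rho(E)\le c\Capa(E)$.
\item[(ii)] For every Radon measure $\mu\ge0$, the norms in $L^{s'}(\R^n)$ of $\II_1\mu$, $\MM_1\mu$, $\PP_1\mu$ and $\PP_2\mu$ are comparable, with constants depending only on the data.
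\item[(iii)] Let $\mu\ge0$ be a finite measure with bounded support which vanishes on compact sets of zero $\Capa_1$. For every $\varepsilon>0$ we can write $\mu=\mu'+\mu''$ with $\mu',\mu''\ge0$, $\II_1\mu'\in L^{s'}(\R^n)$ and $\mu''(\R^n)<\varepsilon$.
\end{enumerate}
\end{lem}

For (i) see \cite[Section 5.1]{AH}. Part (ii) consists of the inequalities of Muckenhoupt--Wheeden and Wolff, see \cite[Section 3.6]{AH} and \cite{PV,BNV}. Part (iii) is due to Feyel and de la Pradelle \cite{FP}, see also \cite{BP}.

The next lemma is a local form of an inequality from \cite{MV,PV}. We include the proof of the version that we need.

\begin{lem}\label{lem:G}
Suppose that $\omega(K)\le\Capa_1(K)$ for all compact $K$, and that $\omega(\R^n\setminus B_2)=0$. Then $G:=1+(\PP_1\omega)^{s'}$ satisfies
\begin{align*}
\int_{B_2}G\d x\le c,\qquad \PP_1G\le c\,G^\kappa\quad\text{in }\R^n .
\end{align*}
\end{lem}
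\begin{proof}
Let $E$ be a Borel set, and let $\phi\ge0$ with $\|\phi\|_s=1$. Since $\omega(\{\II_1\phi>\tau\})\le\tau^{-s}$, we have
\begin{align*}
\int_E\II_1\phi\d\omega\le\int_0^\infty\min\{\omega(E),\tau^{-s}\}\d\tau=c\,\omega(E)^{1/s'}.
\end{align*}
By duality and Lemma \ref{lem:cap} (ii),
\begin{align}\label{testing}
\int_{\R^n}\big(\PP_1(\omega|_E)\big)^{s'}\d x\le c\,\omega(E).
\end{align}
The choice $E=B_2$ gives the first claim.

Fix $x$, and put $r_i=2^{-i}$ and $a_i=r_i^{p-n}\omega(B_{r_i}(x))$ for $i\ge-1$. By Lemma \ref{lem:cap} (i), $a_i\le c\,r_i^{p-ps}$, and hence $r_i^pa_i^{s'}\le c\,a_i$. Let $i\ge0$ and $y\in B_{r_i}(x)$. In the sum defining $\PP_1\omega(y)$, the terms with index $j\ge i$ involve only the restriction of $\omega$ to $B_{r_{i-1}}(x)$. A term with index $j<i$ is at most $c\,a_{j-1}^\theta$. Thus \eqref{testing} gives
\begin{align*}
r_i^{p-n}\int_{B_{r_i}(x)}(\PP_1\omega)^{s'}\d y
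&\le c\,a_{i-1}+c\,r_i^p\Big(\sum_{-1\le j<i}a_j^\theta\Big)^{s'/\theta}\\
&\le c\,a_{i-1}+c\,r_i^p\max_{-1\le j<i}2^{(i-j)p/2}a_j^{s'}
\le c\max_{-1\le j<i}2^{-(i-j)p/2}a_j .
\end{align*}
We raise this to the power $\theta$ and sum over $i$. Since $a_{-1}\le c$, the result is $\PP_1G(x)\le c\,(1+\PP_1\omega(x))$.
\end{proof}

\subsection{Auxiliary tools}
We need one parabolic and two elliptic estimates. The first is a De Giorgi type lemma. It follows from \cite[Lemma 3.1]{LS} and Chebyshev's inequality; see also \cite[Lemma 8.1]{VV}.

\begin{lem}\label{lem:DG}
There are $\nu_o,\sigma\in(0,1)$, depending only on the data, with the following property. Let $v$ be a weak solution to \eqref{eq} in $Q=B_r(x)\times(t-k^{1-\kappa}r^p,t)$ such that $0\le v\le k$ and $\fint_Qv\le\nu_ok$. Then $v\le\sigma k$ a.e. in a smaller backward cylinder with the same vertex $(x,t)$.
\end{lem}

Part (i) below is the estimate of Kilpel\"ainen and Mal\'y \cite{KM}, in the version for subsolutions given in \cite[Chapter 3]{MZ}. Part (ii) is Trudinger's weak Harnack inequality \cite{Tr}. Both apply because $p-1<\frac\gamma\beta<\frac{n(p-1)}{n-p}$.

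\begin{lem}\label{lem:ell}
Let $w\in W^{1,p}_{\rm loc}(\R^n)$ be bounded and nonnegative.
\begin{enumerate}
\item[(i)] If $-\nabla\cdot A(x,\nabla w)\le\nu$ for a measure $0\le\nu\in W^{-1,p'}_{\rm loc}(\R^n)$, then for $R>0$ and a.e. $x$,
\begin{align*}
w(x)\le c\Big(\fint_{B_R(x)}w^{\gamma/\beta}\d y\Big)^{\beta/\gamma}+c\int_0^R\Big(\frac{\nu(B_r(x))}{r^{n-p}}\Big)^{\frac1{p-1}}\frac{\d r}r .
\end{align*}
\item[(ii)] If $-\nabla\cdot A(x,\nabla w)+Lw^{p-1}\ge0$ in $B_7$, then
\begin{align*}
\Big(\fint_{B_2}w^{\gamma/\beta}\d x\Big)^{\beta/\gamma}\le c_L\essinf_{B_1}w,
\end{align*}
where $c_L$ depends only on $L$ and the data.
\end{enumerate}
\end{lem}

\section{$L^1$-Harnack inequality on compact sets}
The goal of this section is the following estimate. When $K$ is a ball and $k=0$, it reduces to the usual $L^1$-Harnack inequality.

\begin{theo}\label{theo:L1}
Let $u$ be a solution with initial trace $\mu$. For every compact set $K\subset B_\rho(x_o)$, every $t>0$ and every $k\ge0$,
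\begin{align}\label{L1cap}
\mu(K)\le c\int_{B_{2\rho}(x_o)}(u(t)-k)_+\d x+c\,\big(t+k^{1-\kappa}\rho^p\big)^s\Capa_\rho(K).
\end{align}
\end{theo}

We start by estimating the flux with a negative power of the solution as test function, as in \cite[Section 5]{VV}. It will be important to keep the exponent $\gamma<1$ on the right-hand side, since this makes the maximal theorem available. Put $N:=p/(1-\gamma)$.

\begin{lem}\label{lem:flux}
Let $u$ be a regular solution and $J\subset[0,\infty)$ a compact interval. Let $\zeta\in C^1_c(B_{2r}(y);[0,1])$ satisfy $|\nabla\zeta|\le L/r$, and set
\begin{align*}
Y(t):=\int\zeta^Nu(t)\d x,\qquad h:=\Big(\fint_J\fint_{B_{2r}(y)}(\zeta^Nu)^\gamma\d x\d t\Big)^{1/\gamma}.
\end{align*}
For every $\delta\in(0,1]$ there is a constant $C$, depending only on $\delta$, $L$ and the data, such that
\begin{align}
\label{flux1}\sup_JY&\le(1+\delta)\inf_JY+C|J|\,r^{n-p}h^\kappa,\\
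\label{flux2}\sup_JY&\le(1+\delta)\inf_JY+C|J|^sr^{n-ps}.
\end{align}
\end{lem}
\begin{proof}
We may assume that $h>0$. In this proof $c$ may also depend on $L$. Write $w=u^\beta$ and $a=\frac\gamma\kappa-1>0$, so that $w^{(1+a)(p-1)}=u^\gamma$. For $l>0$ we test the equation with $\zeta^N(w+l)^{-a}$ on $\R^n\times J$. This is justified by mollification in time, as in \cite[Lemma 5.2]{VV}. The time term is the increment of $\int\zeta^NF(u)\d x$, where
\begin{align*}
0\le F(u)=\int_0^u(z^\beta+l)^{-a}\d z\le l^{-a}u .
\end{align*}
We use \eqref{struct1}, Young's inequality and the bound $(w+l)^{p-1-a}\le l^{-ap}(w+l)^{(1+a)(p-1)}$ to obtain
\begin{align}\label{energy}
D:=l^a\iint\frac{\zeta^N|\nabla w|^p}{(w+l)^{1+a}}\d x\d t\le c\sup_JY+cX,
\end{align}
where
\begin{align*}
X:=r^{-p}l^{-a(p-1)}\iint\zeta^{N-p}(w+l)^{(1+a)(p-1)}\d x\d t .
\end{align*}
Next we test with $\zeta^N$. By H\"older's inequality,
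\begin{align*}
\osc_JY\le\frac cr\iint\zeta^{N-1}|\nabla w|^{p-1}\d x\d t\le c\,D^{\frac{p-1}p}X^{\frac1p}.
\end{align*}
Choose $l=h^\beta$. Since $N-p=N\gamma$, we get $X\le c|J|r^{n-p}h^\kappa$. Now \eqref{energy} and Young's inequality give
\begin{align*}
\osc_JY\le\tfrac\delta4\sup_JY+C|J|r^{n-p}h^\kappa,
\end{align*}
which implies \eqref{flux1}. Finally, $h\le c\,r^{-n}\sup_JY$, so that
\begin{align*}
C|J|r^{n-p}h^\kappa\le\tfrac\delta4\sup_JY+C'|J|^sr^{n-ps}.
\end{align*}
This proves \eqref{flux2}.
\end{proof}

\begin{lem}\label{lem:trace}
Every solution $u$ has an initial trace. For $\tau>0$, the function $u(\tau+\cdot)$ is a solution with initial trace $u(\tau)$.
\end{lem}
\begin{proof}
Passing to the limit in \eqref{flux2}, we see that
\begin{align*}
Y(t_1)\le(1+\delta)Y(t_2)+C(\delta,\zeta)|t_1-t_2|^s\qquad\text{for all }t_1,t_2>0 .
\end{align*}
As $\delta$ is arbitrary, $Y$ is continuous and has a finite limit at $t=0$. Every nonnegative $\varphi\in C_c(\R^n)$ is a uniform limit of multiples of functions $\zeta^N$ supported in a fixed ball. Both claims follow.
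\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:L1}]
We may assume that $x_o=0$ and $\rho=1$. Put $t_*:=t+k^{1-\kappa}$. It is enough to prove that
\begin{align}\label{L1reg}
\int_Ef\d x\le c\int_{B_2}(S_tf-k)_+\d x+c\,t_*^s\Capa_1(E)
\end{align}
for bounded integrable $f\ge0$ and open sets $E\subset B_1$. Indeed, we can apply \eqref{L1reg} with $f=u_j(\tau)$ and with $t-\tau$ in place of $t$. We then let $j\to\infty$ and $\tau\to0$, and take the infimum over $E\supset K$.

Let $\omega=f\chi_E\d x$ and $M=\omega(\R^n)$, and put $v(\tau)=S_\tau(f\chi_E)$. By \eqref{contr} we have $v(\tau)\le S_\tau f$ and $\int v(\tau)\d x\le M$. Set $e=(v(t)-k)_+\chi_{B_2}$. We may assume that $M>0$ and that $\|e\|_1\le\varepsilon M$, where $\varepsilon=\varepsilon(n)\le\frac14$ is fixed below, since otherwise \eqref{L1reg} is clear. Then \eqref{flux2} gives $M\le2\varepsilon M+ck+ct^s$, and therefore
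\begin{align}\label{Mbound}
M\le c\,t_*M^\kappa .
\end{align}

Let $r_i=2^{-i}$ and $\delta=2^{-n-2}$, and define
\begin{align*}
E':=\Big\{y\in E:\ \int_{B_{r_i}(y)}e\d x\le\delta\,\omega(B_{r_i}(y))\text{ for all }i\ge0\Big\}.
\end{align*}
The Besicovitch covering theorem shows that $\omega(E\setminus E')\le c_n\delta^{-1}\|e\|_1$. We fix $\varepsilon$ so small that $\omega(E')\ge M/2$.

We now estimate the potential of $\omega':=\omega|_{E'}$. Set $\bar v=\fint_0^tv(\tau)\d\tau$ and
\begin{align*}
H:=\mathcal M\big(\min\{v(t),k\}\big)+t\,\big(\mathcal M(\bar v^\gamma)\big)^{\kappa/\gamma}.
\end{align*}
The maximal theorem in $L^{s'}$ and in $L^{1/\gamma}$ yields
\begin{align}\label{Hbound}
\|H\|_{s'}\le c\,k^{1-\kappa}M^\kappa+c\,tM^\kappa=c\,t_*M^\kappa .
\end{align}
Fix $y\in E'$ and put $b_i=r_i^{p-n}\omega(B_{r_i}(y))$. For $i\ge1$ we have $B_{r_{i-1}}(y)\subset B_2$, and \eqref{flux1} together with Jensen's inequality gives
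\begin{align*}
\omega(B_{r_i}(y))\le2\int_{B_{r_{i-1}}(y)}\big(e+\min\{v(t),k\}\big)\d x+c\,t\,r_i^{n-p}\Big(\fint_{B_{r_{i-1}}(y)}\bar v^\gamma\d x\Big)^{\kappa/\gamma}.
\end{align*}
By the choice of $\delta$, this implies $b_i\le\frac12b_{i-1}+cH(x)$ for every $x\in B_{r_i}(y)$. Since $b_0\le M$, iteration leads to
\begin{align*}
b_i\le M+cH(x)\qquad\text{for all }i\ge0\text{ and }x\in B_{r_i}(y).
\end{align*}
If a ball $B_{r_{i+1}}(x)$ contains a point $y\in E'$, then it is contained in $B_{r_i}(y)$. Consequently $\MM_1\omega'\le cM\chi_{B_2}+cH$. From \eqref{Mbound}, \eqref{Hbound} and Lemma \ref{lem:cap} (ii) we conclude that $\|\II_1\omega'\|_{s'}\le c\,t_*M^\kappa$.

If now $\phi\ge0$ and $\II_1\phi\ge1$ on $E$, then
\begin{align*}
\frac M2\le\int\II_1\phi\d\omega'=\int\phi\,\II_1\omega'\d x\le c\,t_*M^\kappa\|\phi\|_s .
\end{align*}
Hence $M\le c\,t_*^s\Capa_1(E)$, and \eqref{L1reg} is proved.
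\end{proof}

\section{Potential estimate}
We turn to the bound from above.

\begin{theo}\label{theo:pot}
Let $u$ be a solution with initial trace $\mu$. For all $t,R>0$ and a.e. $x\in\R^n$,
\begin{align}\label{pot}
u(x,t)\le c\Big(\frac{\PP_R\mu(x)}t\Big)^{s'}+c\Big(\frac t{R^p}\Big)^s .
\end{align}
\end{theo}

The proof is divided into three lemmas. Although there is no $L^1$--$L^\infty$ estimate in the range \eqref{range}, one does hold in a ball where the initial datum vanishes. Its constant does not depend on the length of the time interval.

\begin{lem}\label{lem:zero}
Let $v$ be a regular solution with $v(0)=0$ in $B_R$. Let $t>0$ and $M=\sup_{0\le\tau\le t}\int_{B_R}v(\tau)\d x$. Then $v(\tau)\le cMR^{-n}$ a.e. in $B_{R/2}$, for all $\tau\in[0,t]$.
\end{lem}
\begin{proof}
We may assume that $M>0$. Extended by zero to negative times, $v$ is a weak solution in $B_R\times(-\infty,t)$. Let $k(\varrho)$ be its essential supremum over $B_\varrho\times(0,t)$. If $\varrho+r\le R$, then Lemma \ref{lem:DG} applies at every vertex in $B_\varrho\times(0,t]$, with $k=\max\{k(\varrho+r),M/(\nu_o|B_r|)\}$. Therefore
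\begin{align*}
k(\varrho)\le\sigma\max\{k(\varrho+r),\,cMr^{-n}\}.
\end{align*}
We start from $\varrho=R/2$ and use the increments $\frac12(1-b)b^iR$, where $b=\sigma^{1/n}$ and $i\ge0$. After $i$ steps we have $k(R/2)\le\max\{\sigma^i\|v\|_\infty,\,cMR^{-n}\}$. It remains to let $i\to\infty$ and to use the continuity of $v$ in time.
\end{proof}

The next lemma says that the mass in a small ball is controlled by the initial mass in the concentric balls around it.

\begin{lem}\label{lem:noconc}
Let $u$ be a solution with initial trace $\mu$. Let $x\in\R^n$, $t,R>0$ and $r_i=2^{-i}R$. Then for all $i\ge2$,
\begin{align}\label{noconc}
r_i^{p-n}\int_{B_{r_i}(x)}u(t)\d y\le c\max_{0\le j\le i}2^{-(i-j)p/2}\,\frac{\mu(B_{r_j}(x))}{r_j^{n-p}}+c\,2^{-ip/2}\,t^sR^{p-ps}.
\end{align}
\end{lem}
\begin{proof}
Take $x=0$. Suppose first that $u(\tau)=S_\tau f$ is regular, and set
\begin{align*}
M_j:=\sup_{0\le\tau\le t}\int_{B_{r_j}}u(\tau)\d y,\qquad F_j:=\int_{B_{r_j}}f\d y .
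\end{align*}
Let $v$ be the regular solution with datum $f\chi_{\R^n\setminus B_{r_j}}$. By \eqref{contr}, $v\le u$ and $\int(u-v)(\tau)\d y\le F_j$. By Lemma \ref{lem:zero}, $v\le cM_jr_j^{-n}$ in $B_{r_{j+1}}\times[0,t]$. Hence, for every $l\ge1$,
\begin{align*}
M_{j+l}\le F_j+c_*2^{-ln}M_j ,
\end{align*}
where $c_*$ depends only on the data. Fix $l$ such that $c_*2^{-lp/2}\le\frac12$. The numbers $y_j=r_j^{p/2-n}M_j$ then satisfy
\begin{align*}
y_{j+l}\le c\,r_j^{p/2-n}F_j+\tfrac12y_j,\qquad y_{j+1}\le2^ny_j .
\end{align*}
Moreover, $M_2\le2F_1+c\,t^sR^{n-ps}$ by \eqref{flux2}. It follows that
\begin{align*}
y_i\le c\max_{1\le j\le i}r_j^{p/2-n}F_j+c\,t^sR^{p/2-ps},\qquad i\ge2 .
\end{align*}
After multiplication by $r_i^{p/2}$, this is \eqref{noconc} with the maximum restricted to $j\ge1$.

For a general solution, we apply this estimate to the approximating regular solutions, restarted at a time $\tau\in(0,t)$. We pass to the limit in the approximation and then let $\tau\to0$. Only finitely many balls are involved, and $\limsup_{\tau\to0}\int_{B_{r_j}}u(\tau)\d y\le\mu(B_{r_{j-1}})$. This gives \eqref{noconc}.
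\end{proof}

The last step is to regard \eqref{eq} as an elliptic equation at each fixed time. Let $u$ be a regular solution. By \eqref{BC}, $\partial_tu\le su/t$ in the sense of distributions. Using a countable dense family of nonnegative test functions in $x$, we conclude that for a.e. $t>0$
\begin{align}\label{nu}
\nu_t:=\frac st\,u(t)-\nabla\cdot A(x,\nabla u^\beta(t))\ge0\quad\text{in }\mathcal D'(\R^n).
\end{align}
Thus $\nu_t$ is a Radon measure, and it belongs to $W^{-1,p'}_{\rm loc}(\R^n)$.

\begin{lem}\label{lem:step}
Let $u$ be a solution, $0<t_1<t_2\le2t_1$ and $R>0$. Then for a.e. $x$,
\begin{align}\label{step}
u(x,t_2)^\kappa\le c\Big(\fint_{B_R(x)}u(t_1)^\gamma\d y\Big)^{\kappa/\gamma}+\frac c{t_2-t_1}\,\PP_R[u(t_1)](x).
\end{align}
\end{lem}
\begin{proof}
Suppose that $u$ is regular. For $0\le\varphi\in C_c^\infty(\R^n)$, the equation and \eqref{BC} give
\begin{align*}
\int_{t_1}^{t_2}\!\!\int\varphi\d\nu_t\d t=\int_{t_1}^{t_2}\!\!\int\frac st\,u\varphi\d y\d t+\int(u(t_1)-u(t_2))\varphi\d y\le2^s\int u(t_1)\varphi\d y .
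\end{align*}
By monotone convergence, for every open ball $B$,
\begin{align}\label{nuint}
\int_{t_1}^{t_2}\nu_t(B)\d t\le2^s\int_Bu(t_1)\d y .
\end{align}
We apply Lemma \ref{lem:ell} (i) to $w=u^\beta(t)$ and $\nu=\nu_t$. Since $\theta\le\frac1{p-1}$, the last integral in that estimate is at most $c\,(\PP_R\nu_t(x))^{1/(p-1)}$. By \eqref{BC} we have $u(t_2)\le2^su(t)$ and $u(t)\le2^su(t_1)$ for $t\in(t_1,t_2)$. Therefore, for a.e. $x$ and a.e. $t\in(t_1,t_2)$,
\begin{align*}
u(x,t_2)^{\kappa\theta}\le c\Big(\fint_{B_R(x)}u(t_1)^\gamma\d y\Big)^{\kappa\theta/\gamma}+c\sum_{i=0}^\infty\Big(\frac{\nu_t(B_{r_i}(x))}{r_i^{n-p}}\Big)^\theta,\qquad r_i=2^{-i}R .
\end{align*}
We average over $t$. As $\theta\le1$, Jensen's inequality and \eqref{nuint} yield \eqref{step}.

Now let $u_j\to u$ as in Definition \ref{def:sol}, and put $g_j=|u_j(t_1)-u(t_1)|$. On any ball $B_\varrho$ we have $\PP_Rg_j\le cR^p\mathcal M(g_j\chi_{B_{\varrho+R}})$, and this tends to zero in measure. Hence \eqref{step} passes to the limit a.e. along a subsequence.
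\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:pot}]
We use \eqref{step} with $t_1=t/2$, $t_2=t$ and radius $R/4$. Every $z\ge0$ satisfies $z^\kappa\le R^pz/t+(t/R^p)^{s\kappa}$. Applying this to the mean value of $u(t/2)$ over $B_{R/4}(x)$, and recalling that $\gamma<1$, we obtain
\begin{align*}
u(x,t)^\kappa\le\frac ct\,\PP_{R/4}[u(t/2)](x)+c\Big(\frac t{R^p}\Big)^{s\kappa}.
\end{align*}
Raising \eqref{noconc} to the power $\theta$ and summing over $i\ge2$ gives
\begin{align*}
\PP_{R/4}[u(t/2)](x)\le c\,\PP_R\mu(x)+c\,t^sR^{p-ps}.
\end{align*}
Since $s-1=s\kappa$, the last term equals $c\,t\,(t/R^p)^{s\kappa}$, and \eqref{pot} follows.
\end{proof}

\section{Initial traces}
\begin{proof}[Proof of Theorem \ref{theo:trace}]
Let $\mu$ be the initial trace of a solution $u$, and let $K$ be compact with $\Capa_1(K)=0$. Choose $\rho\ge1$ such that $K\subset B_\rho$. Then $\Capa_\rho(K)=0$, and Theorem \ref{theo:L1} gives
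\begin{align*}
\mu(K)\le c\int_{B_{2\rho}}(u(1)-k)_+\d x\xrightarrow[k\to\infty]{}0 .
\end{align*}

Conversely, suppose that $\mu$ vanishes on compact sets of zero capacity. Let $\psi_j$ be the standard mollifier of radius $2^{-j}$. Set $f_j=(\mu|_{B_j})*\psi_j$ and $u_j(t)=S_tf_j$. We show in three steps that a subsequence converges to a solution with trace $\mu$.

\noindent\textbf{Step 1: Equi-integrability.}
Fix $\varrho,t,\varepsilon>0$, and split $\mu|_{B_{\varrho+2}}=\mu'+\mu''$ as in Lemma \ref{lem:cap} (iii). For $j\ge\varrho+2$, the function $f_j':=f_j-\mu''*\psi_j$ is nonnegative and agrees with $\mu'*\psi_j$ in $B_{\varrho+1}$. The integral of $\mu'*\psi_j$ over $B_r(x)$ is at most $\mu'(B_{2r}(x))$ if $r\ge2^{-j}$, and at most $c\,(2^jr)^n\mu'(B_{2^{1-j}}(x))$ otherwise. Hence $\PP_1f_j'\le c\,\PP_2\mu'$ in $B_\varrho$. By Theorem \ref{theo:pot},
\begin{align*}
S_tf_j'\le c\,(\PP_2\mu'/t)^{s'}+c\,t^s\quad\text{a.e. in }B_\varrho .
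\end{align*}
The right-hand side does not depend on $j$, and it is integrable over $B_\varrho$ by Lemma \ref{lem:cap} (ii). By \eqref{contr}, $\|u_j(t)-S_tf_j'\|_1<\varepsilon$. Since $\varepsilon$ is arbitrary, the sequence $u_j(t)$ is equi-integrable on $B_\varrho$.

\noindent\textbf{Step 2: Convergence for almost every time.}
By \eqref{flux2}, the functions $u_j(t)$ are bounded in $L^1_{\rm loc}(\R^n)$, uniformly for bounded $t$. For $L>0$ consider $z_j=\min\{t^{-s}u_j,L\}^\beta$. These functions are uniformly bounded, and by \eqref{BC} they are nonincreasing in $t$. Their spatial gradients are bounded in $L^p_{\rm loc}(\R^n\times(0,\infty))$, by \eqref{energy} with $l=1$. Thus $(z_j)$ is bounded in $BV_{\rm loc}$. A diagonal argument in $L$ gives a subsequence along which $u_j$ converges almost everywhere. By Step 1 and Vitali's theorem, $u_j(t)$ converges in $L^1_{\rm loc}(\R^n)$ for a.e. $t$.

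\noindent\textbf{Step 3: The remaining times and the trace.}
Let $Y_j(t)=\int\zeta^Nu_j(t)\d x$, with $\zeta$ as in Lemma \ref{lem:flux}. By \eqref{flux2}, the functions $Y_j$ are bounded and equicontinuous on compact subsets of $[0,\infty)$. For $0<t'<t$, \eqref{BC} shows that
\begin{align*}
\int\zeta^N\big|(t/t')^su_j(t')-u_j(t)\big|\d x=(t/t')^sY_j(t')-Y_j(t).
\end{align*}
This tends to zero as $t'\to t$, uniformly in $j$. Choosing $t'$ among the times found in Step 2, we see that $u_j(t)$ is a Cauchy sequence in $L^1_{\rm loc}(\R^n)$ for every $t>0$. Its limit $u$ is a solution. Since $Y_j(0)\to\int\zeta^N\d\mu$, the equicontinuity at $t=0$ shows that the initial trace of $u$ is $\mu$.
\end{proof}

\begin{rem}\label{rem:distr}
Although we do not use it, solutions satisfy \eqref{eq} in the sense of distributions, with $\nabla u^\beta$ defined through truncations. By \eqref{nu} and \eqref{nuint}, the distributions $\nabla\cdot A(x,\nabla u_j^\beta)$ are locally bounded as measures. The argument of Boccardo and Murat \cite{BM} then gives a.e. convergence of the gradients along a subsequence. The fluxes are locally equi-integrable by \eqref{energy} and H\"older's inequality.
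\end{rem}

\section{Local boundedness and extinction}
We prove boundedness by iterating the potential estimate. Thanks to Lemma \ref{lem:G}, the same function $G$ describes the unbounded part of the sol*ution at each step, while its coefficient decays at a doubly exponential rate.

\begin{proof}[Proof of Theorem \ref{theo:bdd}]
Part (ii) is Theorem \ref{theo:L1} with $k=\esssup_{B_{2\rho}(x_o)}u(t)$. The quantity $\Theta(\mu;B_\rho(x_o))$ is nondecreasing in $\rho$. Hence $\Theta_o$ is well defined, and the last assertion of the theorem follows from (i) and (ii).

To prove (i), we rescale so that $x_o=0$, $\rho=1$ and $t=3$. We must find $\varepsilon>0$, depending only on the data, such that $\Theta(\mu;B_2)\le\varepsilon$ implies $u(3)\le c$ in $B_1$. Since $\Capa_2\le\Capa_1$, Lemma \ref{lem:G} applies to $\omega=\varepsilon^{-s}\mu|_{B_2}$. Let $G$ be the function defined there.

\noindent\textbf{Step 1: The iteration.}
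Let $t_i=2-2^{-i}$ and $h_i=t_{i+1}-t_i=2^{-i-1}$. We construct numbers $\varepsilon_i$, $k_i$ and radii $\varrho_i\ge\frac32$ such that
\begin{align}\label{ind}
u(t_i)\le\varepsilon_iG+k_i\quad\text{a.e. in }B_{\varrho_i}.
\end{align}
By Theorem \ref{theo:pot} with $R=\frac14$, this holds for $i=0$ with $\varrho_0=\frac74$, $\varepsilon_0=c\,\varepsilon^{ss'}$ and any $k_0\ge c$. We fix $k_0\ge1$, depending only on the data, so large that in addition $\sum_i(h_ik_0^{\kappa-1})^{1/p}\le\frac14$.

Suppose that \eqref{ind} holds for some $i$, with $k_i\ge k_0$. Put
\begin{align*}
R_i:=(h_ik_i^{\kappa-1})^{1/p},\qquad\varrho_{i+1}:=\varrho_i-R_i .
\end{align*}
Lemma \ref{lem:G} shows that $\PP_{R_i}[u(t_i)]\le c\,\varepsilon_iG^\kappa+c\,k_iR_i^p$ in $B_{\varrho_{i+1}}$. We apply Theorem \ref{theo:pot} to the solution $u(t_i+\cdot)$ and obtain, a.e. in this ball,
\begin{align*}
u(t_{i+1})\le c\Big(\frac{\varepsilon_i}{h_i}\Big)^{s'}G+c\Big(\frac{k_iR_i^p}{h_i}\Big)^{s'}+c\Big(\frac{h_i}{R_i^p}\Big)^s\le b\Big(\frac{\varepsilon_i}{h_i}\Big)^{s'}G+b\,k_i .
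\end{align*}
Here $b\ge2$ depends only on the data. Thus \eqref{ind} holds for all $i$, with
\begin{align*}
\varepsilon_{i+1}=b\,2^{(i+1)s'}\varepsilon_i^{s'},\qquad k_i=b^ik_0 .
\end{align*}
The choice of $k_0$ ensures that $\varrho_i\ge\frac32$.

\noindent\textbf{Step 2: Higher integrability.}
The numbers $\varepsilon_i\exp((s')^i)$ satisfy the same recursion as $\varepsilon_i$. Since $s'>1$, the fast convergence lemma \cite[Lemma 3.4]{VV} shows that they stay bounded if $\varepsilon$ is small enough in terms of the data. We fix such an $\varepsilon$.

By \eqref{BC} and \eqref{ind}, we have $u(2)\le2^s(\varepsilon_iG+k_i)$ a.e. in $B_{3/2}$ for every $i$. Therefore
\begin{align*}
\big|B_{3/2}\cap\{u(2)>2^{s+1}b^ik_0\}\big|\le\varepsilon_i\int_{B_2}G\d x\le c\exp\big(-(s')^i\big).
\end{align*}
In particular, $\|u(2)\|_{L^n(B_{3/2})}\le c$.

\noindent\textbf{Step 3: Conclusion.}
For $x\in B_1$ and $r\le\frac12$, H\"older's inequality gives $r^{p-n}\int_{B_r(x)}u(2)\d y\le c\,r^{p-1}$. Hence $\PP_{1/2}[u(2)]\le c$ in $B_1$. A last application of Theorem \ref{theo:pot}, now to $u(2+\cdot)$, yields $u(3)\le c$ a.e. in $B_1$.
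\end{proof}

The extinction theorem is obtained by letting the radius tend to infinity.

\begin{proof}[Proof of Theorem \ref{theo:ext}]
Since $\Capa_\rho\ge\Capa$, we have $\Theta(\mu;B_{2\rho})\le\Theta(\mu)$ for every $\rho$. If $t\ge c\,\Theta(\mu)$, then Theorem \ref{theo:bdd} (i) gives $u(t)\le c\,(t/\rho^p)^s$ in $B_\rho$ for every $\rho$, so that $u(t)\equiv0$.

Next, let $K$ be compact and choose $\rho$ with $K\subset B_\rho$. Theorem \ref{theo:L1} with $k=0$ and Lemma \ref{lem:cap} (i) show that
\begin{align*}
\mu(K)\le c\int_{\R^n}u(t)\d x+c\,t^s\Capa(K).
\end{align*}
This proves the lower bounds in both \eqref{exttime} and \eqref{massformula}.

It remains to prove the upper bound in \eqref{massformula}. Let $\tau=t/c$, where $c$ is the constant in the first paragraph of this proof. Take a maximal family of disjoint compact sets $K_i$ with $\int_{K_i}f\d x>\tau^s\Capa(K_i)$. It is at most countable, because $f$ is integrable. Let $E$ be its union and $f'=f\chi_{\R^n\setminus E}$. By maximality and inner regularity, $\Theta(f')\le\tau$, and hence $S_tf'=0$. Now \eqref{contr} gives $\int u(t)\d x\le\int_Ef\d x$. If $K$ is a finite union of the sets $K_i$, then $\tau^s\Capa(K)\le\int_Kf\d x$ by subadditivity, and so
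\begin{align*}
\int_Kf\d x\le2\Big[\int_Kf\d x-\frac{\tau^s}2\Capa(K)\Big]\le2\,\mathcal K(2^{-1/s}\tau).
\end{align*}
Letting $K$ increase to $E$ completes the proof.
\end{proof}

\section{Harnack estimates}
After the waiting time, the solution is bounded at the natural scale. The zero order term in \eqref{nu} then becomes a bounded potential, and the elliptic weak Harnack inequality is available.

\begin{proof}[Proof of Theorem \ref{theo:harnack}]
We rescale so that $x_o=0$ and $\rho=t=1$. If the constant in the waiting time is large enough, Theorem \ref{theo:bdd} (i) gives $u(\frac12)\le c_1$ a.e. in $B_8$, where $c_1$ depends only on the data. Put $k:=\essinf_{B_1}u(1)$.

\noindent\textbf{Step 1: An integral bound.}
We claim that
\begin{align}\label{weakH}
\Big(\fint_{B_2}u(\tfrac32)^\gamma\d x\Big)^{1/\gamma}\le c\,k .
\end{align}
Let $u_j$ be as in Definition \ref{def:sol}. Define $g_j=\min\{u_j(\frac12),c_1\}$ in $B_8$ and $g_j=u_j(\frac12)$ elsewhere. Then $\|g_j-u_j(\frac12)\|_1\to0$. By \eqref{contr}, the functions $v_j(\tau):=S_{\tau-1/2}\,g_j$ converge to $u(\tau)$ in $L^1_{\rm loc}(\R^n)$ for every $\tau>\frac12$. By Theorem \ref{theo:pot}, $v_j\le c$ in $B_7\times[1,\frac32]$, and hence $v_j\le c\,v_j^\kappa$ there. It follows from \eqref{nu} that, for a.e. $\tau\in(1,\frac32)$, the function $w=v_j^\beta(\tau)$ satisfies
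\begin{align*}
-\nabla\cdot A(x,\nabla w)+c\,w^{p-1}\ge0\quad\text{in }B_7 .
\end{align*}
Fix such a $\tau$. Using \eqref{BC} twice, together with Lemma \ref{lem:ell} (ii), we get
\begin{align*}
\Big(\fint_{B_2}v_j(\tfrac32)^\gamma\d x\Big)^{1/\gamma}\le c\Big(\fint_{B_2}v_j(\tau)^\gamma\d x\Big)^{1/\gamma}\le c\essinf_{B_1}v_j(\tau)\le c\essinf_{B_1}v_j(1).
\end{align*}
The essential infimum is upper semicontinuous with respect to convergence in $L^1$. Letting $j\to\infty$ proves \eqref{weakH}.

\noindent\textbf{Step 2: The supremum bound.}
For $i\ge0$ set
\begin{align*}
t_i:=\tfrac32+2^{-i-1},\qquad\varrho_i:=2-2^{-i},\qquad Z_i:=\esssup_{B_{\varrho_i}}u(t_i)^\kappa .
\end{align*}
By \eqref{BC} and the bound on $u(\frac12)$, we have $Z_i\le c$. In particular $u(t_i)\le cZ_i$ in $B_{\varrho_i}$. We apply Lemma \ref{lem:step} between the times $t_{i+1}<t_i$, with $R=2^{-i-1}$. For $x\in B_{\varrho_i}$ the ball $B_R(x)$ lies in $B_{\varrho_{i+1}}$. By \eqref{BC} and \eqref{weakH}, the first term on the right-hand side of \eqref{step} is at most $c\,2^{in\kappa/\gamma}k^\kappa$. The second is at most $c\,2^iR^pZ_{i+1}$. Thus
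\begin{align*}
Z_i\le c\,2^{in\kappa/\gamma}k^\kappa+c\,2^{-(p-1)i}Z_{i+1}.
\end{align*}
Since $p>1$ and the sequence $(Z_i)$ is bounded, iteration gives
\begin{align*}
Z_0\le k^\kappa\sum_{i=0}^\infty c^{i+1}\,2^{in\kappa/\gamma}\,2^{-(p-1)i(i-1)/2}\le c\,k^\kappa .
\end{align*}
As $t_0=2$ and $\varrho_0=1$, this is \eqref{harnack}.
\end{proof}

\end{document}
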